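# Continuity for the filtration equation: no condition for nonlocal diffusion, a sharp condition for local diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded weak solutions of $\partial_t v+\mathcal L\varphi(v)=0$, where $\varphi$ is continuous and nondecreasing and $\mathcal L$ has measurable, time-dependent coefficients. If $\mathcal L$ is nonlocal of order $\sigma\in(0,2)$, we prove that $\varphi(v)$ is always continuous, with an explicit modulus. If $\mathcal L$ is of second order, continuity holds for every $\varphi$ in dimensions $N\le2$, but can fail for $N\ge3$, even for the Laplacian. Under a mild concavity assumption, a modulus of continuity $\omega$ for $\varphi$ then guarantees continuity of $\varphi(v)$ if and only if $\int_0^1\omega^{-N/(N-2)}=\infty$.

## 1. Introduction

Let $\varphi:\mathbb R\to\mathbb R$ be continuous and nondecreasing. We consider the equations

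$$\partial_t v+\mathcal Lu=0,\qquad u=\varphi(v), \tag{N}$$

$$\partial_t v=\operatorname{div}F,\qquad u=\varphi(v). \tag{L}$$

Equivalently, $v\in\beta(u)$ for the maximal monotone graph $\beta=\varphi^{-1}$. These equations include porous medium, fast diffusion and multi-phase Stefan problems.

In (N), $\mathcal L$ is associated with the form

$$\mathcal E_t(u,\zeta)=\frac12\iint (u(x)-u(y))(\zeta(x)-\zeta(y))J(x,y,t)\,dx\,dy .$$

The kernel $J$ is measurable and symmetric in $x,y$. For some $\sigma\in(0,2)$,

$$\Lambda^{-1}\mathbf 1_{\{|x-y|\le1\}}\le J(x,y,t)\,|x-y|^{N+\sigma}\le\Lambda .$$

In (L), $F$ is any measurable field, for example $A(x,t,u,\nabla u)$, with

$$F\cdot\nabla u\ge\Lambda^{-1}|\nabla u|^2,\qquad |F|\le\Lambda|\nabla u| .$$

A *solution* in $Q=B_1\times(-1,0)$ is a distributional solution with $|v|\le M$ and $u=\varphi(v)$ in $Q$. For (L) we require $u\in L^2_{\rm loc}H^1_{\rm loc}$. For (N) we require $u\in L^2_{\rm loc}H^{\sigma/2}_{\rm loc}$ in $Q$, and that $u$ be defined for all $x\in\mathbb R^N$ with

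$$\Theta:=\sup_t\int_{|y|>1}|u(y,t)-\varphi(0)|\,|y|^{-N-\sigma}dy<\infty .$$

The basic regularity question is: for which $\varphi$ is $u$ continuous?

### Previous results

**Nonlocal diffusion.** Athanasopoulos and Caffarelli [AC] treated the fractional Laplacian by the extension method. For rough kernels, de Pablo, Quirós and Rodríguez treated degenerate equations in [PQR1] and singular equations in [PQR2]. The latter paper proves continuity when $\beta\in C^1$ and $c|s|^{p-1}\le\beta'(s)\le C$. Under a regular variation hypothesis it also gives Hölder continuity at each point, but not uniformly near $\{u=0\}$.

The two-phase Stefan problem was treated by Athanasopoulos, Caffarelli and Milakis [ACM], and with a logarithmic modulus by Kim, Lee and Prasad [KLP2]. For pure powers, local Hölder estimates are in [KLP1], and Li [Li] proves continuity when the tail is only integrable in time. In these works the nonlinearity has a single exceptional level.

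**Local diffusion.** The case of one singular level is classical [CE, D1, S, Z]. DiBenedetto and Vespri [DV] considered arbitrary *coercive* graphs, meaning that $\varphi$ is Lipschitz. They proved continuity for general operators when $N=2$, and for the Laplacian when $N\ge3$.

For rough coefficients in all dimensions, graphs with isolated jumps were treated by Gianazza and Vespri [GV] and by Gianazza and Liao [GL]. In [GL, §1.2], continuity for a general graph is described as the ultimate, still unachieved, goal. The sequels to [GL], which I have not been able to consult, treat wider classes of graphs. Discontinuous solutions are known for elliptic–parabolic equations, which correspond to discontinuous $\varphi$ [DG].

### New results

A *modulus* is a concave increasing bijection $\omega$ of $[0,\infty)$. We say that $\varphi$ has modulus $\omega$ if $|\varphi(a)-\varphi(a')|\le\omega(|a-a'|)$ on $[-M,M]$.

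**Theorem 1.** *Let $\varphi$ be any continuous nondecreasing function, with modulus $\omega$, and let $v$ solve (N) in $Q$.*

*(a) The function $u$ is continuous. For $X,Y\in B_{1/2}\times(-\frac12,0)$ with $0<|X-Y|\le\frac12$,*

$$|u(X)-u(Y)|\le C\,\omega\!\left(\frac1{\log(1/|X-Y|)}\right),\qquad C=C(N,\sigma,\Lambda,M,\Theta,\omega(1)).$$

*(b) Suppose that $\varphi$ is strictly increasing and quasisymmetric on $[-M,M]$, that is,*

$$K^{-1}\le\frac{\varphi(s+h)-\varphi(s)}{\varphi(s)-\varphi(s-h)}\le K .$$

*Then $u,v\in C^\alpha_{\rm loc}(Q)$ with $\alpha=\alpha(N,\sigma,\Lambda,K)>0$.*

Part (a) allows $\beta$ to have dense jumps, a Cantor part, and points of infinite-order flatness. Part (b) covers all powers. It also covers hypothesis $(\mathrm H_2)$ of [PQR2], which makes $\beta'(s)\,ds$ a doubling measure. It therefore gives the uniform Hölder estimate that was not obtained there.

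Call a modulus *admissible* if $\omega^{1+\gamma}$ is concave for some $\gamma>0$. Every continuous $\varphi$ has an admissible modulus, since $\omega$ can be replaced by $C\sqrt\omega$.

**Theorem 2.** *Let $\omega$ be admissible, and consider the condition*

$$N\le2\qquad\text{or}\qquad\int_0^1\frac{d\tau}{\omega(\tau)^{N/(N-2)}}=\infty. \tag{O}$$

*(a) If (O) holds and $\varphi$ has modulus $\omega$, then $u$ is continuous for every solution of (L). Its interior modulus of continuity depends only on $N,\Lambda,M,\omega$.*

*(b) If (O) fails, there are a function $\varphi$ with modulus $\omega$, strictly increasing on $[0,1]$, and a solution $0\le v\le1$ of $\partial_tv=\Delta\varphi(v)$ in $\mathbb R^{N+1}$ such that $\varphi(v)$ has no continuous representative.*

Thus, for $N\ge3$, continuity holds for all $\varphi\in C^{0,m}$ exactly when $m\ge(N-2)/N$. The case $m=1$ is the DiBenedetto–Vespri problem for rough coefficients in every dimension. An instance of (b) in $\mathbb R^3$, with $t_-=\max\{-t,0\}$, is

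$$v=\min\{1,\;t_-^2/|x|^4\},\qquad \partial_tv=\Delta\big(2v^{1/4}-v^{1/2}\big).$$

### Method

In both proofs we reduce the oscillation of $v$, rather than that of $u$, and the main estimates have constants independent of $\varphi$.

For (N), the "good term" of [CCV] is used to raise a time-dependent level of $v$. Moving levels were used to absorb tails in [KW, Li].

For (L), we localize the rearrangement method of Talenti and Vázquez [T, V]. We then run a De Giorgi iteration in which the measures are prescribed and the levels depend on time. The final alternative follows DiBenedetto's scheme [D2], and Lemma 5.1 is a rough-coefficient analogue of the Herrero–Pierre estimate [HP].

## 2. Conventions

Pointwise statements and suprema are understood almost everywhere. Individual times are always Lebesgue points of $t\mapsto v(t)\in L^1_{\rm loc}$, interior to the interval of existence. Time derivatives are distributional. Cutoffs are Lipschitz, compactly supported and $[0,1]$-valued. Unless stated otherwise, $c$ and $C$ depend only on $N,\Lambda,\sigma$. We write $\psi=\omega^{-1}$.

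Both classes of equations are invariant under parabolic zooming. They are also invariant under $(v,u)\mapsto\pm(v-a,\,u-\varphi(a))$, which preserves the modulus of the nonlinearity.

We use the standard chain rule [AL, C]. If $g$ is Lipschitz, $\Psi'=g\circ\varphi$, and $\zeta(x)$ is a cutoff, then

$$\frac d{dt}\int\Psi(v)\zeta=\langle\partial_tv,\,g(u)\zeta\rangle. \tag{2.1}$$

Indeed, for nondecreasing $g$, convexity places $\Psi(v(t+h))-\Psi(v(t))$ between $g(u(t))\,(v(t+h)-v(t))$ and $g(u(t+h))\,(v(t+h)-v(t))$. Divide by $h$ and use that $\partial_tv$ lies locally in the dual of the energy space. The general case follows by linearity.

## 3. The nonlocal equation

In Lemma 3.1 and Proposition 3.2, $v\ge0$ solves (N) in $B_1\times(0,T)$ and $\varphi(0)=0$. The lower bound on $J$ holds for $|x-y|\le2$. The number $k>0$ satisfies

$$\sup_t\int_{|y|>1}u_-(y,t)|y|^{-N-\sigma}dy\le k .$$

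Put

$$f(t)=\int_{B_1}u(\cdot,t),\qquad G(u)=\frac k{u+k},\qquad b(v)=\int_0^vG(\varphi(s))\,ds .$$

Subscripts $x,y$ denote evaluation at these points. For a cutoff $\eta$ supported in $\overline B_{7/8}$ and a function $\chi:B_1\to[0,1]$, let

$$R(\chi,t)=(C_0k-c_0f(t))\int\chi\eta^2+k\iint_{B_1\times B_1}\min(\chi_x,\chi_y)(\eta_x-\eta_y)^2J .$$

This is Lipschitz in $\chi\in L^1$, uniformly in $t$.

**Lemma 3.1.** *There are $c_0,C_0>0$ such that, for every $\ell\ge0$ with $\varphi(\ell)\le k$,*

$$\frac d{dt}\int(b(\ell)-b(v))_+\eta^2\le R(\mathbf 1_{\{v<\ell\}},t).$$

*Proof.* Let $\kappa=\varphi(\ell)$. Since $\varphi$ may be constant near $\ell$, the indicator $\mathbf 1_{\{v<\ell\}}$ need not be a function of $u$. We therefore introduce an auxiliary Lipschitz function $\theta:B_1\to[0,1]$.

Let $j_\varepsilon$ equal $1$ on $(-\infty,0]$, equal $0$ on $[\varepsilon,\infty)$, and be affine in between. Put

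$$\chi^\varepsilon(x,w)=(1-\theta(x))\,j_\varepsilon(w-\kappa+\varepsilon)+\theta(x)\,j_\varepsilon(w-\kappa),$$

$$\Psi^\varepsilon(x,a)=\int_a^\ell\chi^\varepsilon(x,\varphi(s))G(\varphi(s))\,ds .$$

By (2.1), $\frac d{dt}\int\Psi^\varepsilon(x,v)\eta^2=\mathcal E_t(u,\chi^\varepsilon G\eta^2)$, where $\chi^\varepsilon=\chi^\varepsilon(x,u)$.

Pairs with one point outside $B_1$ contribute at most $C(k+\varepsilon)\int\chi^\varepsilon\eta^2$. The rest is the integral, against $J$, over $\{x,y\in B_1:u_x<u_y\}$ of

$$-(\chi^\varepsilon_x-\chi^\varepsilon_y)G_x\eta_x^2(u_y-u_x)+\chi^\varepsilon_y(u_x-u_y)(G_x\eta_x^2-G_y\eta_y^2).$$

For $a,a'>0$ we have $(a-a')(p^2/a-q^2/a')\le(p-q)^2$. So the second term is at most $k\chi^\varepsilon_y(\eta_x-\eta_y)^2$.

For the first term, note that

$$\chi^\varepsilon_x-\chi^\varepsilon_y\ge-|\theta_x-\theta_y|\,\mathbf 1_{\{u_y-u_x<2\varepsilon\}} .$$

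By dominated convergence, its positive part contributes $o(1)$ in $L^1_{\rm loc}(dt)$. The pairs with $u_y>k+\varepsilon$ contribute at most $-c\int\chi^\varepsilon G\eta^2\int_{B_1}(u-k-\varepsilon)_+$.

Let $\varepsilon\to0$. Then $\chi^\varepsilon\to\chi=\mathbf 1_{\{u<\kappa\}}+\theta\mathbf 1_{\{u=\kappa\}}$; write $\Psi=\lim\Psi^\varepsilon$. We have $G\ge\frac12$ where $\chi\neq0$, and $\chi_y\le\chi_x$ when $u_x<u_y$. Hence

$$\int\Psi(x,v)\eta^2\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}R(\chi,t)\,dt .$$

By approximation this holds for measurable $\theta$. Choose $\theta=\mathbf 1_{\{v(t_2)<\ell\}}$. Then $\Psi(x,a)\le(b(\ell)-b(a))_+$ for all $a\ge0$, with equality at $a=v(x,t_2)$. Moreover,

$$|\chi-\mathbf 1_{\{v(t)<\ell\}}|\le|\mathbf 1_{\{v(t_2)<\ell\}}-\mathbf 1_{\{v(t)<\ell\}}| .$$

Take $t_2=t_1+h$, divide by $h$, and let $h\to0$ in distributions in $t_1$. Continuity of translations in $L^1$ gives the claim. ∎

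**Proposition 3.2.** *If $\varphi\big(2c_0\int_0^Tf\big)\le k$, then*

$$v(x,t)\ge c_0\int_0^tf-CkT\qquad\text{in }B_{1/2}\times(0,T).$$

*Proof.* Let $s_*=c_0\int_0^Tf$, so that $b(2s_*)\ge s_*$. For $s\le s_*$, the function $H(s,t)=\int(s-b(v))_+\eta^2$ satisfies

$$\partial_tH\le R(\mathbf 1_{\{b(v)<s\}},t),\qquad\partial_sH=\int_{\{b(v)<s\}}\eta^2 .$$

Put $s(t)=c_0\int_0^tf-C_1kt$, with $C_1$ to be chosen. Test the first inequality with nonnegative functions $\phi(s(t)-s)\zeta(t)$ and integrate in $s$. For almost every $h>0$, with $A=\{x\in B_1:b(v)<s(t)-h\}$, we get

$$\frac d{dt}H(s(t)-h,t)\le(C_0-C_1)k\int_A\eta^2+k\iint_{A\times A}(\eta_x-\eta_y)^2J. \tag{3.1}$$

Also $H(s(t)-h,t)=0$ for small $t$.

Let $r_n=\frac12+2^{-n-1}$. Let $\eta_n$ equal $1$ on $B_{r_{n+1}}$, vanish outside $B_{(r_n+r_{n+1})/2}$, and satisfy $|\nabla\eta_n|\le C2^n$. Given $h_*>0$, choose $h_n\in(0,h_*)$ for which (3.1) holds with $\eta_n$, and with $h_{n+1}-h_n\ge2^{-n-3}h_*$. Let $A_n(t)$ be the corresponding sets, and put

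$$S_n=\sup_t|A_n(t)\cap B_{r_n}|,\qquad\gamma=\min\{1,\tfrac{2-\sigma}N\},\qquad a=\max\{8^{1/\gamma},2^{N+3}\}.$$

We prove by induction that $S_n\le|B_1|a^{-n}$. Assume this up to index $n$.

For $E\subset B_1$ we have $\iint_{E\times E}|x-y|^{2-N-\sigma}\le C|E|^{1+\gamma}$. If $x\in\operatorname{supp}\eta_n$ and $y\in B_{r_j}\setminus B_{r_{j+1}}$ with $j<n$, then $|x-y|\ge2^{-j-4}$. Since $A_n\subset A_j$,

$$\iint_{A_n\times A_n}(\eta_{n}(x)-\eta_{n}(y))^2J\le C4^nS_n^{1+\gamma}+C\sum_{j<n}2^{j(N+\sigma)}S_j\int_{A_n}\eta_n^2 .$$

By the induction hypothesis, the coefficient of the last integral is at most a constant $C_2$ independent of $n$. Set $C_1=C_0+C_2$. Integrating (3.1) gives

$$2^{-n-3}h_*S_{n+1}\le CkT\,4^nS_n^{1+\gamma},\qquad\text{so}\qquad S_{n+1}\le C\frac{kT}{h_*}S_n .$$

The induction closes when $h_*$ is a large constant times $kT$. Thus $v\ge b(v)\ge s(t)-h_*$ in $B_{1/2}$. ∎

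For an interval $I=[a_-,a_+]$ with $d=|\varphi(I)|>0$, call $\mu>0$ *allowed* if

$$\varphi(a_-+\mu)-\varphi(a_-)\le\varepsilon_0d\qquad\text{and}\qquad\varphi(a_+)-\varphi(a_+-\mu)\le\varepsilon_0d .$$

The constant $\varepsilon_0\in(0,\frac12)$ is fixed in the next proof. Put $c_1=1/(2c_0|B_1|)$.

**Lemma 3.3.** *Let $\mu$ be allowed, let $T=c_1\mu/d$, and let $J$ be as above. Suppose that a solution satisfies $v\in I$ in $B_1\times(-T,0)$ and*

$$\sup_t\int_{|y|>1}\operatorname{dist}(u,\varphi(I))\,|y|^{-N-\sigma}dy\le\varepsilon_0d .$$

*Then one of the bounds $v\ge a_-+\mu/16$, $v\le a_+-\mu/16$ holds throughout $B_{1/2}\times(-T/2,0)$.*

*Proof.* After a reflection, the mean of $u-\varphi(a_-)$ over $B_1\times(-T,-T/2)$ is at least $d/2$. Apply Proposition 3.2 to $v-a_-$ with $k=\varepsilon_0d$. This is permitted because $2c_0\int f\le\mu$. For $t>-T/2$ it gives $v-a_-\ge\mu/8-Cc_1\varepsilon_0\mu$. Choose $\varepsilon_0$ small. ∎

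**Proof of Theorem 1.** Center all cylinders at a point of $B_{1/2}\times(-\frac12,0]$. Start from $I_0=[-M,M]$. Given $I_n$ and an allowed $\mu_n$, nonincreasing in $n$, put

$$d_n=|\varphi(I_n)|,\qquad r_n=r_0\rho^n,\qquad T_n=c_1r_n^\sigma\mu_n/d_n .$$

We apply Lemma 3.3 in $B_{r_n}\times(-T_n,0)$. It gives $I_{n+1}\subset I_n$ with

$$|I_{n+1}|=|I_n|-\mu_n/16,\qquad v\in I_{n+1}\ \text{ in }B_{r_n/2}\times(-T_n/2,0).$$

Let us check its hypotheses. Since $\mu_n$ is allowed, $d_{n+1}\ge d_n/2$. So $r_{n+1}\le r_n/2$ and $T_{n+1}\le T_n/2$ for small $\rho$.

For $n\ge1$, the function $\operatorname{dist}(u,\varphi(I_n))$ vanishes on $B_{r_{n-1}/2}$, and it is at most $d_j$ on $B_{r_{j-1}/2}$ for $1\le j<n$. Hence, for every $n\ge0$, the rescaled tail is at most

$$C\sum_{j<n}\rho^{\sigma(n-j)}d_j+C\Theta r_n^\sigma\le Cd_n\Big(\sum_{i\ge1}(2\rho^\sigma)^i+\frac{\Theta r_0^\sigma}{d_0}\Big).$$

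It therefore suffices to fix $\rho=\rho(N,\sigma,\Lambda)$ small, and to take $r_0\le\frac12$ with $\Theta r_0^\sigma\le cd_0$ and $T_0\le\frac12$.

(a) Fix $\mu\in(0,1]$. The choice $\mu_n=\mu$ is allowed as long as $d_n\ge\omega(\mu)/\varepsilon_0$. Since $\omega(\mu)\ge\omega(1)\mu$, we can take $r_0=c\mu^{1/\sigma}$, with $c$ depending on the data in the theorem.

The process stops after at most $32M/\mu$ steps. So $\operatorname{osc}u\le\omega(\mu)/\varepsilon_0$ on a backward cylinder of radius and height $e^{-C/\mu}$. This and the concavity of $\omega$ prove (a).

(b) Each half of an interval carries at most the fraction $K/(K+1)$ of the increment of $\varphi$. Thus $\mu_n=2^{-i}|I_n|$ is always allowed if $(K/(K+1))^i\le\varepsilon_0$. Then

$$|I_n|=2M(1-2^{-i-4})^n,\qquad T_n\ge c_12^{-i}r_n^\sigma|I_n|/d_0 .$$

Hence $v$ is Hölder continuous, with an exponent depending only on $N,\sigma,\Lambda,K$. The same bisection shows that $\varphi$ is Hölder continuous, with an exponent depending only on $K$. ∎

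## 4. Estimates for the local equation

In this section $v\ge0$ solves (L) and $\varphi(0)=0$. For $k\ge0$ in the range of $\varphi$, put $\beta(k)=\min\{\ell\ge0:\varphi(\ell)\ge k\}$. Then $\{u<k\}=\{v<\beta(k)\}$ and $\beta\ge\psi$.

If $g\ge0$ is Lipschitz and nonincreasing and $\Psi'=-g\circ\varphi$, then (2.1) gives

$$\frac d{dt}\int\Psi(v)\eta^2=\int F\cdot\nabla(g(u)\eta^2)\le-\frac1\Lambda\int|g'(u)||\nabla u|^2\eta^2+2\Lambda\int g(u)\eta|\nabla u||\nabla\eta|. \tag{4.1}$$

If $G>0$ is Lipschitz and $b'=G\circ\varphi$, then for every $\ell\ge0$,

$$\frac d{dt}\int(b(\ell)-b(v))_+\eta^2\le\int_{\{u<\varphi(\ell)\}}F\cdot\nabla(G(u)\eta^2). \tag{4.2}$$

To see this, use the test function $\chi^\varepsilon G\eta^2$ of Lemma 3.1. The term containing $\partial_w\chi^\varepsilon$ is nonpositive. Since $F=0$ almost everywhere on $\{u=\varphi(\ell)\}$, the term containing $\nabla\theta$ tends to zero, and the remaining term tends to the right side of (4.2). Now choose $\theta$ as in that lemma.

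### 4.1 Short-time propagation

**Lemma 4.1.** *There is $c_*>0$ with the following property. If $v(0)\ge\ell$ on $B_r$, $0<\mu\le\ell$, $0<h<r$ and $\varphi(\ell)T\le c_*h^2\mu$, then $v\ge\ell-\mu$ in $B_{r-h}\times(0,T)$.*

*Proof.* If $\varphi(\ell)=0$, use (4.2) with $G=1$. Otherwise, by covering and by rescaling $x,t,u,v$, assume $\mu=\varphi(\ell)=1$ and $T\le c_*$. It suffices to pass from $B_1$ to $B_{1/2}$.

Take $r_n,\eta_n$ as in Proposition 3.2, and put

$$\ell_n=\ell-1+2^{-n},\qquad U_n=(\varphi(\ell_n)-u)_+,$$

$$S_n=\sup_t|\{v<\ell_n\}\cap B_{r_n}|,\qquad X_n=\int_0^T\!\!\int_{B_{r_n}}U_n^2 .$$

By (4.1) with $g(u)=U_n$, we have $\iint\eta_n^2|\nabla U_n|^2\le C4^nX_n$. The Faber–Krahn inequality for $\eta_nU_n$, and (4.2) with $G=1$, give respectively

$$X_{n+1}\le C4^nS_n^{2/N}X_n,\qquad S_{n+1}\le C8^n(TS_nX_n)^{1/2}.$$

In particular $S_1,X_1\le CT$. Fix first $\varepsilon$ and then $c_*$ small. By induction, $S_n\le\varepsilon2^{-Nn}$ and $X_n\le\varepsilon2^{-(N+6)n}$ for $n\ge1$. So $S_n\to0$. ∎

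### 4.2 A local rearrangement inequality

Fix $\ell,\kappa>0$ and a cutoff $\eta$. Put

$$dm=\eta^2dx,\qquad b(v)=\int_0^v\frac{ds}{\varphi(s)+\kappa},\qquad s_0=b(\ell),\qquad z=\log(u+\kappa)=Z(b(v)).$$

The function $Z$ is continuous and nondecreasing. Let $H(s,t)=\int(s-b(v))_+\,dm$. For $\alpha>0$ define

$$b_*(\alpha,t)=\max\{s\in[0,s_0]:m(b(v)<s)\le\alpha\},\qquad z_*=Z(b_*),$$

$$V(\alpha,t)=\max_{0\le s\le s_0}\big(\alpha s-H(s,t)\big)=\int_0^\alpha b_*(\alpha',t)\,d\alpha' .$$

The maximum defining $V$ is attained at $b_*$. For $y\le Z(s_0)$,

$$y\le z_*(\alpha,t)\iff m(z<y)\le\alpha. \tag{4.3}$$

Let $P(y,t)$ be the perimeter of $E_y=\{z<y\}$ with weight $\eta^2$. Suppose that $\eta^2\ge\theta$ on a ball $B$, and that $|E_y\cap B|$ and $|B\setminus E_y|$ are both at least $a>0$. The relative isoperimetric inequality then gives

$$P(y,t)\ge c\,\theta\,a^{1-1/N}. \tag{4.4}$$

**Lemma 4.2.** *There is a measurable $D_*\ge0$ such that, for every $\alpha>0$,*

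$$\partial_tV(\alpha,t)\ge\Lambda^{-1}D_*(\alpha,t)-C\int_{\{z<z_*(\alpha,t)\}}|\nabla\eta|^2, \tag{4.5}$$

*and, for almost every $t$ and all $\alpha'<\alpha''$,*

$$\int_{\alpha'}^{\alpha''}D_*\,d\alpha\ge\int_{z_*(\alpha',t)}^{z_*(\alpha'',t)}P(y,t)^2\,dy. \tag{4.6}$$

*Proof.* Let $G(u)=1/(u+\kappa)$ and $q=F\cdot\nabla(G(u)\eta^2)$. Then $q\le C|\nabla\eta|^2$, and $q=0$ where $\nabla z=0$. Thus $e(y,t)=\int_{E_y}q$ is continuous in $y$. It is locally integrable in $t$ with values in $C([Z(0),Z(s_0)])$. By (4.2), $\partial_tH(s,t)\le e(Z(s),t)$ for every $s\in[0,s_0]$.

By the coarea formula, the images of $|\nabla z|\,dm$ and $|\nabla z|^2dm$ under $z$ are absolutely continuous. The first has density $P$. Call the density of the second $D$.

Use (4.1) with $g=G\int_z^\infty\phi(y)\,dy$, where $\phi\ge0$ is bounded and supported in $[Z(0),Z(s_0)]$. Since $\phi$ is arbitrary,

$$\partial_tH(s,t)\le(e-\Lambda^{-1}D)(Z(s),t) \tag{4.7}$$

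whenever $Z(s)$ lies outside a Borel null set. We include in this set the countably many values with more than one preimage. Set $D(y,\cdot)=0$ for $y$ in this set. Then (4.7) holds for every $s$.

Next replace $D(y,t)$ by $\liminf_{h\downarrow0}h^{-1}\int_t^{t+h}D(y,\tau)\,d\tau$. For each $y$ this changes $D$ only on a null set of times. Put $D_*(\alpha,t)=D(z_*(\alpha,t),t)$.

Using $b_*(\alpha,t)$ as a competitor at time $t+h$, we obtain

$$V(\alpha,t+h)-V(\alpha,t)\ge\int_t^{t+h}(\Lambda^{-1}D-e)(z_*(\alpha,t),\tau)\,d\tau .$$

For almost every $t$, the time averages of $e$ converge uniformly in $y$. Also $e$ is bounded above. Dividing by $h$ and applying Fatou's lemma gives (4.5).

Let $a(y)=m(E_y)$. Cauchy–Schwarz on the sets $\{y\le z<y+\varepsilon\}$ gives $P^2\le Da'$ almost everywhere. By (4.3), the image under $z_*$ of Lebesgue measure on $(\alpha',\alpha'')$ agrees with $da$ on $(z_*(\alpha'),z_*(\alpha''))$. Since $da\ge a'\,dy$, (4.6) follows. ∎

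### 4.3 Pointwise bounds at some time

**Lemma 4.3.** *Let $1\le r-h<r\le4$ and $k=\varphi(\ell)>0$. Let $I$ be a time interval of length $T$. Suppose that $|\{v<\ell\}\cap B_r|\le S$ for at least a quarter of the times in $I$, where $0<S\le|B_1|/2$. Then, at one of these times,*

$$u\ge k\Big(1-CS^{1/N}\Big(\frac1{h^2}+\frac{\ell}{kT}\Big)\Big)\qquad\text{on }B_{r-h}.$$

*Proof.* Choose $r_n\downarrow r-h$ with $r_0=r$ and $r_n-r_{n+1}=ch(n+1)^{-2}$. Let $\eta_n=\zeta_n^N$, where $\zeta_n$ is a standard cutoff between $B_{r_{n+1}}$ and $B_{r_n}$. With $dm_n=\eta_n^2dx$, Hölder's inequality gives

$$\int_E|\nabla\eta_n|^2\le C(n+1)^4h^{-2}m_n(E)^{1-1/N}.$$

Apply §4.2 with $\eta_n$ and $\kappa=k$, so that $0\le V\le\alpha\ell/k$. Put $\alpha_n=2^{-n}S$. Let $y_n(t)$ be $z_*(\alpha_n,t)$ computed with $m_n$.

If $y_{n+1}<y<y_n$, then by (4.3),

$$\alpha_{n+1}<m_{n+1}(E_y)\le|E_y\cap B_{r_{n+1}}|\le m_n(E_y)\le\alpha_n .$$

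Thus, for the measure $m_n$, the level $y$ lies between $z_*(\alpha_{n+1})$ and $z_*(\alpha_n)$. By (4.4), $P(y)\ge c\alpha_n^{1-1/N}$.

Integrate (4.5) over $(\alpha_{n+1},\alpha_n)\times I$ and use (4.6):

$$\alpha_n^{2-2/N}\int_I(y_n-y_{n+1})_+\,dt\le C\alpha_n\Big(\alpha_n\frac\ell k+T(n+1)^4h^{-2}\alpha_n^{1-1/N}\Big).$$

Summing over $n$ gives

$$\frac1T\int_I\sum_n(y_n-y_{n+1})_+\,dt\le CS^{1/N}\Big(\frac1{h^2}+\frac\ell{kT}\Big)=:\varepsilon .$$

At the times in the hypothesis, $y_0=\log2k$. On a subset of them of positive measure, $\inf_ny_n\ge\log2k-5\varepsilon$. Since $|\{z<y_n\}\cap B_{r-h}|\le\alpha_n\to0$, at these times $u+k\ge2ke^{-5\varepsilon}$ on $B_{r-h}$. ∎

**Lemma 4.4.** *Given $\nu,\lambda>0$, there is $\delta\in(0,\frac14)$, independent of $\varphi$, with the following property. Let $v$ be a solution in $B_4\times I$, with $|I|=T$, and let $k>0$. Suppose that $|\{u\ge k\}\cap B_1|\ge\nu$ for at least half of the times, and that $\beta(s)\le\lambda Ts$ for $s\in[\delta k,k]$. Then, at one of these times, $u\ge\delta k/2$ on $B_2$.*

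*Proof.* Let $\kappa=\delta k$. Use (4.1) with $g=\big(\frac1{u+\kappa}-\frac1{k+\kappa}\big)_+$ and $\Psi(\beta(k))=0$. Then

$$0\le\Psi\le\int_0^k\frac{\beta(s)}{(s+\kappa)^2}\,ds\le\lambda T\log\frac2\delta .$$

So $w=\log_+\frac{k+\kappa}{u+\kappa}$ satisfies $\int_I\int_{B_3}|\nabla w|^2\le CT(1+\lambda)\log(2/\delta)$.

At the times in the hypothesis, Poincaré's inequality gives

$$\log^2\!\big(\tfrac1{2\delta}\big)\,|\{u<\kappa\}\cap B_3|\le C_\nu\int_{B_3}|\nabla w|^2 .$$

Hence $|\{u<\kappa\}\cap B_3|\le C_{\nu,\lambda}/\log(1/\delta)$ for at least half of those times. Apply Lemma 4.3 with $\ell=\beta(\kappa)$, $r=3$ and $h=1$, and take $\delta$ small. ∎

### 4.4 Bounds at all times

In this subsection we assume

$$v(0)\ge\ell\ \text{ on }B_2,\qquad|\{v(t)\ge\ell\}\cap B_1|\ge\nu\quad\text{for }0<t<T, \tag{4.8}$$

where $\ell,\nu>0$. This hypothesis persists when $\ell$ is decreased.

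**Lemma 4.5.** *Assume (4.8). Let $1\le r-h<r\le2$, and suppose $|\{v<\ell\}\cap B_r|\le S$ for $0<t<T$. Let $0<S'\le\min\{S,\nu\}$. If*

$$0<\varphi(\ell')\le e^{-\Delta}\varphi(\ell),\qquad\Delta=Ch^{-2}(S/S')^4(S')^{2/N},$$

*with $C$ sufficiently large, then $|\{v<\ell'/4\}\cap B_{r-h}|\le S'$ for $0<t<T$.*

*Proof.* Apply §4.2 with $\kappa=\varphi(\ell')$ and a standard radially nonincreasing cutoff between $B_{r-h}$ and $B_r$. The error term in (4.5) is at most $C'h^{-2}S$. With $s'=b(\ell')$,

$$Z(s_0)-Z(s')=\log\frac{\varphi(\ell)+\kappa}{2\kappa}\ge\frac\Delta2 .$$

Let $z_*(S'/2)<y<Z(s_0)$. Then $m(E_y)>S'/2$ and $|E_y\cap B_r|\le S$. The ball $B=\{\eta^2>S'/(4S)\}$ contains $B_1$, and it satisfies $|E_y\cap B|\ge S'/4$ and $|B\setminus E_y|\ge\nu$. By (4.4),

$$P(y)\ge p:=c\,(S'/S)(S')^{1-1/N}.$$

We now construct a barrier on $[S'/2,2S]$. Let $\underline z$ increase affinely from $Z(s')$ to $Z(s_0)$. By the choice of $\Delta$,

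$$\Lambda^{-1}p^2\underline z'\ge C'h^{-2}S. \tag{4.9}$$

Choose a nondecreasing $\underline b$ with values in $[s',s_0]$ and $Z(\underline b)=\underline z$. Put

$$W(\alpha,t)=\int_{S'/2}^\alpha\underline b-V(\alpha,t).$$

Then $W\le0$ at $t=0$ and at $\alpha=S'/2$. By (4.5),

$$\frac d{dt}\int_{S'/2}^{2S}W_+\,d\alpha\le\int_{\{W>0\}}\big(C'h^{-2}S-\Lambda^{-1}D_*\big)\,d\alpha. \tag{4.10}$$

Fix $t$, and let $(\alpha',\alpha'')$ be a component of $\{W>0\}$ in $(S'/2,2S)$. Since $W(\alpha')=0$, there are points arbitrarily close to $\alpha'$ on its right where $b_*<\underline b$. Hence $z_*(\alpha')\le\underline z(\alpha')$.

Similarly, $z_*(\alpha'')\ge\underline z(\alpha'')$ if $W(\alpha'')=0$. Otherwise $\alpha''=2S$, and both sides of this inequality equal $Z(s_0)$.

By (4.6) and (4.9), each component contributes a nonpositive amount to (4.10). Therefore $W\le0$.

In particular, $S'b_*(S')\ge V(S')\ge S's'/2$, so $m(b(v)<s'/2)\le S'$. The claim follows because $s'\ge\ell'/(2\kappa)$ and $b(v)\le v/\kappa$. ∎

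**Proposition 4.6.** *Assume (4.8), with $T\le\overline T$, and let $\varphi$ have modulus $\omega$. Then*

$$v\ge c(N,\Lambda,\ell,\nu,\overline T,\omega)>0\qquad\text{in }B_1\times(0,T).$$

*Proof.* Call a positive number *controlled* if it has a positive lower bound depending only on the listed quantities. Put

$$r_0=\tfrac74,\qquad r_{n+1}=r_n-\tfrac1{8(n+1)^2},\qquad S_n=2^{-n}S_0,\qquad\varepsilon_n=S_n^{1/(2N)} .$$

Then $r_n>\frac32$. Take $S_0\le\nu$ small, depending only on $N,\Lambda,\nu$. In particular, we require that $\sum\varepsilon_n\le\frac14$, and that $\Delta\le\varepsilon_n$ when Lemma 4.5 passes from $(r_n,S_n)$ to $(r_{n+1},S_{n+1})$.

*Start.* If $\varphi(\ell)\overline T\le c_*\ell/2$, Lemma 4.1 finishes the proof. Otherwise $\varphi(\ell)$ is controlled. Apply Lemma 4.5 with $r=2$, $h=\frac14$, $S=|B_2|$, $S'=S_0$ and $\ell'=\beta(e^{-\Delta}\varphi(\ell))$. The level $\ell_0=\ell'/4$ is controlled, and

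$$|\{v<\ell_n\}\cap B_{r_n}|\le S_n\qquad(0<t<T) \tag{4.11}$$

holds for $n=0$. By Lemma 4.1 again, we may assume that $\varphi(\ell_0)$ is controlled.

*Iteration.* Given $\ell_n$, put

$$k_n=e^{-\varepsilon_n}\varphi(\ell_n),\qquad\ell_n'=\beta(k_n),\qquad\ell_{n+1}=\ell'_n/4 .$$

Lemma 4.5 gives (4.11) for $n+1$. Continue if $\varphi(\ell_{n+1})\ge e^{-\varepsilon_n}k_n$, and stop otherwise.

Every $k_n$ so constructed is at least $\varphi(\ell_0)/2$. Hence $\ell_n'\ge\ell_*:=\psi(\varphi(\ell_0)/2)$, which is controlled. If the process never stops, (4.11) gives $v\ge\ell_*/4$ on $B_{3/2}$.

*Stopping.* Suppose that it stops at $n$. Let $\tau=c_*\ell_n'/(128k_n)$. By Lemma 4.3 at the level $\ell'_n\le\ell_n$, every subinterval of $(0,T)$ of length $\tau$ contains a time at which

$$u\ge(1-C\varepsilon_n^2)k_n\ge e^{-\varepsilon_n}k_n>\varphi(\ell'_n/4)\qquad\text{on }B_{5/4}.$$

At these times, and also at $t=0$, we have $v\ge\ell_n'/4$ on $B_{5/4}$. By Lemma 4.1, $v\ge\ell'_n/8$ on $B_1$ for a further time $\tau$. These intervals cover $(0,T)$, so $v\ge\ell_*/8$. ∎

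## 5. Proof of Theorem 2

Assume first that (O) holds. It is used only in the next lemma, which prevents mass from escaping to infinity. In this section constants may also depend on $M$ and $\omega$.

**Lemma 5.1.** *For every $\mu>0$ there is $R\ge2$ with the following property. Let $0\le v\le2M$ solve (L) in $B_R\times[t_1,t_2]$, with $\varphi(0)=0$ and $t_2-t_1\le1$. If $\int_{B_2}v(t_1)\ge\mu$, then $\int_{B_R}v(t_2)\ge\mu/4$.*

*Proof.* Suppose that the conclusion fails for $R=2^{L+1}$. Put

$$r_j=2^j,\qquad y_j=\mu+\int_{t_1}^{t_2}\!\!\int_{B_{r_j}}v,\qquad\tau_j=\frac{y_{j+1}-y_j}{r_j^N}.$$

Let $1\le j\le L$ and $A_j=B_{r_{j+1}}\setminus B_{r_j}$. Since $u\le\omega(v)$ and $\omega^{1+\gamma}$ is concave,

$$\int_{t_1}^{t_2}\!\!\int_{A_j}u^{1+\gamma}\le Cr_j^N\omega(\tau_j)^{1+\gamma}.$$

Use (4.1) with $g=1+(\kappa/(u+\kappa))^\gamma\in[1,2]$ and a cutoff across $A_j$. Young's inequality gives, for $t\in[t_1,t_2]$,

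$$\int_{B_{r_j}}v(t)\le2\int_{B_R}v(t_2)+Cr_j^{N-2}\big(\kappa+\kappa^{-\gamma}\omega(\tau_j)^{1+\gamma}\big).$$

Let $\kappa\downarrow\omega(\tau_j)$. The right side is then at most $\mu/2+Cr_j^{N-2}\omega(\tau_j)$. Taking $t=t_1$ shows that $\mu\le Cr_j^{N-2}\omega(\tau_j)$. Integrating in $t$ then gives

$$y_j\le Cr_j^{N-2}\omega(\tau_j). \tag{5.1}$$

We claim that $\tau_j\ge\tau_*>0$, with $\tau_*$ independent of $j$ and $L$. For $N\le2$ this follows from (5.1) and $y_j\ge\mu$.

For $N\ge3$, let $q=N/(N-2)$. By (5.1), for $j<L$,

$$\int_{\tau_{j+1}}^{\tau_j}\omega^{-q}\le\tau_j\,\omega(\tau_{j+1})^{-q}\le C\,\frac{y_{j+1}-y_j}{y_{j+1}^q}\le C\int_{y_j}^{y_{j+1}}y^{-q}\,dy .$$

Summing gives $\int_{\tau_j}^{\tau_1}\omega^{-q}\le C\mu^{1-q}$. Since $\tau_1\ge\psi(c\mu)$, condition (O) proves the claim.

Consequently $\tau_*r_{L-1}^N\le y_L\le Cr_L^{N-2}\omega(CM)$. This is false for large $L$. ∎

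**Proposition 5.2.** *For every $\varepsilon>0$ there are $R_*,T_*,\tau_0,\mu_*>0$, depending only on $\varepsilon,N,\Lambda,M,\omega$, with the following property. Let $v$ solve (L) in $B_{R_*}\times(-T_*,0)$, with values in $[a_-,a_+]\subset[-M,M]$. Suppose that $\varphi(a_+)-\varphi(a_-)\ge3\varepsilon$. Then one of the bounds $v\ge a_-+\mu_*$, $v\le a_+-\mu_*$ holds throughout $B_{1/2}\times(-\tau_0,0)$.*

*Proof.* The functions $v^-=v-a_-$ and $v^+=a_+-v$ are nonnegative solutions. Denote the associated functions by $u^\pm$ and $\beta^\pm$. Then $u^-+u^+\ge3\varepsilon$. Choose constants in the following order.

1. Let $\tau_0=\min\{\frac14,\;c_*\psi(\varepsilon)/(32\varepsilon)\}$.
2. By Lemma 4.3, choose $\nu>0$ with this property: if $|\{u^\pm<2\varepsilon\}\cap B_2|\le\nu$ for half of the times in an interval of length $\tau_0$, then $u^\pm\ge\varepsilon$ on $B_1$ at some time in it.
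3. Let $\mu=\nu\psi(\varepsilon)$, and take $R$ from Lemma 5.1.
4. Take $\delta$ from Lemma 4.4, with parameters $\nu R^{-N}$ and $\lambda=48R^2/c_*$.
5. Let $R_*=5R$ and $T_*=1+c_*M/(\delta\varepsilon)$.

After exchanging the signs if necessary, there is $k\in[\delta\varepsilon,\varepsilon]$ such that $\theta=\beta^-(k)/k$ satisfies

$$\beta^\pm(s)\le2\theta s\qquad\text{for }s\in[\delta\varepsilon,\varepsilon]. \tag{5.2}$$

Note that $\psi(\varepsilon)/(2\varepsilon)\le\theta\le2M/(\delta\varepsilon)$. Let

$$n=\lfloor c_*\theta/(8\tau_0)\rfloor\ge2,\qquad I=(-n\tau_0,-\tau_0).$$

Then $|I|\ge c_*\theta/24$.

*Case 1: $u^-\ge\varepsilon$ on $B_1$ at some time in $I$.* Since $n\tau_0\le c_*\theta/8$, Lemma 4.1 gives

$$v^-\ge\beta^-(k)/2\ge\psi(\delta\varepsilon)/2\qquad\text{in }B_{1/2}\times(-\tau_0,0).$$

*Case 2: there is no such time.* Divide $I$ into blocks of length $\tau_0$. In each block, for at least half of the times,

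$$|\{u^+\ge\varepsilon\}\cap B_2|\ge\nu. \tag{5.3}$$

By (5.2), Lemma 4.4 applies to $v^+$ at spatial scale $R$. It gives a time $t_0\in I$ that satisfies (5.3) and at which $v^+\ge\psi(\delta\varepsilon/2)$ on $B_{2R}$.

Every $t\in(t_0,0)$ is preceded, within time $3\tau_0\le1$, by a time satisfying (5.3). At that time $\int_{B_2}v^+\ge\mu$. By Lemma 5.1, $\int_{B_R}v^+(t)\ge\mu/4$. Hence

$$\Big|\Big\{v^+(t)\ge\frac\mu{8|B_R|}\Big\}\cap B_R\Big|\ge\frac\mu{16M}\qquad(t_0<t<0).$$

Apply Proposition 4.6 at scale $R$, with $\ell=\min\{\psi(\delta\varepsilon/2),\,\mu/(8|B_R|)\}$. It gives the required lower bound for $v^+$ in $B_R\times(t_0,0)$. ∎

**Proof of Theorem 2(a).** Fix $\varepsilon>0$. Apply Proposition 5.2 repeatedly, each time rescaling parabolically by a fixed factor. As long as $\operatorname{osc}u\ge3\varepsilon$, each step shortens the range of $v$ by $\mu_*$. After at most $2M/\mu_*$ steps we therefore have $\operatorname{osc}u<3\varepsilon$. The size of the final cylinder depends only on $\varepsilon$, the data, and the distance to the parabolic boundary. ∎

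**Proof of Theorem 2(b).** Let $q=N/(N-2)$ and $\Phi(s)=\int_s^1\omega^{-q}$. By assumption $\Phi(0)<\infty$. Define

$$\varphi(s)=\frac1{\Phi(0)}\int_0^s\Phi\,d\omega\qquad(0\le s\le1),$$

and extend $\varphi$ by constants. It is strictly increasing on $[0,1]$. It has modulus $\omega$, because $d\varphi\le d\omega$ and $\omega$ is subadditive.

Let $a=(2(N-2)/\Phi(0))^{1/2}$. For $t<0$ put

$$w=\Big(\frac{a\sqrt{-t}}{|x|}\Big)^{N-2},\qquad v=\min\{1,\psi(w)\},$$

and put $v=0$ for $t\ge0$.

For $t<0$ we have $u=U(w)$, where $U'(w)=\Phi(\min\{1,\psi(w)\})/\Phi(0)$ is locally Lipschitz on $(0,\infty)$. Both $u$ and $v$ are constant on $\{w\ge\omega(1)\}$, which contains a neighborhood of the negative time axis. Elsewhere $w$ is harmonic in $x$, and $w^{1-q}=|x|^2/(a^2|t|)$. Hence, almost everywhere on $\{w<\omega(1)\}$,

$$\Delta u=U''(w)|\nabla w|^2=-\frac{\psi'(w)\,w^{-q}}{\Phi(0)}\,\frac{(N-2)^2w^2}{|x|^2}=-\frac{N-2}{2|t|}\,w\,\psi'(w)=\partial_tv .$$

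Since $v$ and $\nabla u$ are locally Lipschitz for $t<0$, the equation holds there in distributions.

Moreover, $\int|\nabla u|^2dx\le C|t|^{(N-2)/2}$, and $v(t)\to0$ in $L^1_{\rm loc}$ as $t\uparrow0$. So $v$ is a solution in all of $\mathbb R^{N+1}$.

Finally, $u=\varphi(1)>0$ on a paraboloid $\{t<0,\ |x|\le c\sqrt{-t}\}$, while $u=0$ for $t>0$. No representative of $u$ is continuous at the origin. ∎

## References

[AC] I. Athanasopoulos, L. Caffarelli, *Continuity of the temperature in boundary heat control problems*, Adv. Math. 224 (2010).

[ACM] I. Athanasopoulos, L. Caffarelli, E. Milakis, *The two-phase Stefan problem with anomalous diffusion*, arXiv:2111.15600.

[AL] H. W. Alt, S. Luckhaus, *Quasilinear elliptic-parabolic differential equations*, Math. Z. 183 (1983).

[C] J. Carrillo, *Entropy solutions for nonlinear degenerate problems*, Arch. Ration. Mech. Anal. 147 (1999).

[CCV] L. Caffarelli, C. H. Chan, A. Vasseur, *Regularity theory for parabolic nonlinear integral operators*, J. Amer. Math. Soc. 24 (2011).

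[CE] L. Caffarelli, L. C. Evans, *Continuity of the temperature in the two-phase Stefan problem*, Arch. Ration. Mech. Anal. 81 (1983).

[D1] E. DiBenedetto, *Continuity of weak solutions to certain singular parabolic equations*, Ann. Mat. Pura Appl. 130 (1982).

[D2] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[DG] E. DiBenedetto, R. Gariepy, *Local behavior of solutions of an elliptic-parabolic equation*, Arch. Ration. Mech. Anal. 97 (1987).

[DV] E. DiBenedetto, V. Vespri, *On the singular equation $\beta(u)_t=\Delta u$*, Arch. Ration. Mech. Anal. 132 (1995).

[GL] U. Gianazza, N. Liao, *Continuity of the temperature in a multi-phase transition problem*, arXiv:2109.04435.

[GV] U. Gianazza, V. Vespri, *Continuity of weak solutions of a singular parabolic equation*, Adv. Differential Equations 8 (2003).

[HP] M. A. Herrero, M. Pierre, *The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$*, Trans. Amer. Math. Soc. 291 (1985).

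[KLP1] K. Kim, H.-S. Lee, H. Prasad, *Local Hölder regularity for nonlocal porous media and fast diffusion equations with general kernel*, arXiv:2504.15735.

[KLP2] K. Kim, H.-S. Lee, H. Prasad, *Logarithmic continuity for the nonlocal degenerate two-phase Stefan problem*, arXiv:2504.17383.

[KW] M. Kassmann, M. Weidner, *The parabolic Harnack inequality for nonlocal equations*, Duke Math. J. 173 (2024).

[Li] Z. Li, *Continuity of solutions to nonlocal nonlinear diffusion equations*, arXiv:2611.11235.

[PQR1] A. de Pablo, F. Quirós, A. Rodríguez, *Nonlocal filtration equations with rough kernels*, Nonlinear Anal. 137 (2016).

[PQR2] A. de Pablo, F. Quirós, A. Rodríguez, *Regularity theory for singular nonlocal diffusion equations*, arXiv:1710.02303.

[S] P. Sacks, *Continuity of solutions of a singular parabolic equation*, Nonlinear Anal. 7 (1983).

[T] G. Talenti, *Elliptic equations and rearrangements*, Ann. Scuola Norm. Sup. Pisa (4) 3 (1976).

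[V] J. L. Vázquez, *Symmetrization and mass comparison for degenerate nonlinear parabolic and related elliptic equations*, Adv. Nonlinear Stud. 5 (2005).

[Z] W. Ziemer, *Interior and boundary continuity of weak solutions of degenerate parabolic equations*, Trans. Amer. Math. Soc. 271 (1982).
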